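# Exact controllability of the bilinear Schrödinger equation in every dimension, in any time, with one control

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every bounded Lipschitz domain of $\mathbb R^d$, we construct $C^1$ potentials $W$ for which $i\partial_t\psi=(-\Delta+V+u(t)W)\psi$ is globally exactly controllable in arbitrarily small time. One continuous scalar control joins any two sufficiently regular unit states. No assumption is made on the spectrum. The potentials with this property are dense, but meagre, in the $C^1$ closure of $C_c^\infty$.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$ be a bounded connected Lipschitz domain and let $V\in C^\infty(\overline\Omega;\mathbb R)$. Let $H=-\Delta+V$ with Dirichlet conditions, and consider
$$i\partial_t\psi=H\psi+u(t)W(x)\psi ,\tag{1}$$
where $W$ is real and bounded and $u$ is a real control.

Exact controllability on the whole unit sphere of $L^2$ is impossible [1]. As Boscain, Chittaro, Mason and Sigalotti [2] explain, one therefore asks for approximate controllability, or for controllability between eigenstates. Using two controls and conical eigenvalue intersections, they spread an eigenstate over several levels with prescribed populations. Their error is $O(1/T)$ in time $T$, and the relative phases are not controlled. We ask whether such transfers can be made exactly, phases included.

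### Previous results

* **Dimension one.** Local exact controllability is due to Beauchard [3] and Beauchard–Laurent [4], and a global large-time result to Nersesyan [5]. Small-time global exact controllability was recently proved on the circle, with five controls and also for nonlinear equations. Buffe–Duca–Robert [6] treat a class of states, and Nersesyan [7] treats all unit states of $H^2$.
* **Approximate control in higher dimension.** It holds generically in large time [8, 9], and in small time for suitable systems with several controls [10, 11]. On $\mathbb T^d$ it holds in Sobolev norms between nowhere vanishing states [12].
* **Exact control in higher dimension.** The linearization at the ground state has a positive minimal time for spectral controllability when $d=2$, and is not spectrally controllable when $d=3$ [13]. Exact results use an infinite-dimensional control [14] or infinite time [15].

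Beauchard and Laurent [4, §5] ask whether exact controllability extends to higher dimensions. Nersesyan and Nersisyan [15], who work with smooth potentials, suggest that it fails in finite time. To my knowledge, no finite-time exact controllability theorem with finitely many controls was known for $d\ge2$, apart from problems that reduce to one dimension.

### New results

Let $C_0^1$ be the closure of $C_c^\infty(\Omega;\mathbb R)$ in $C^1(\overline\Omega)$.

**Theorem 1.** *For every $d\ge1$ and all $\Omega,V$ as above, there are an integer $s$ and $W^\sharp\in C_0^1$ with the following property. Let $W\in W^\sharp+C_c^\infty(\Omega;\mathbb R)$, let $T>0$, and let $\psi_0,\psi_1\in D(H^s)$ have unit $L^2$ norm. Then there is $u\in C([0,T];\mathbb R)$ such that the solution of (1) with $\psi(0)=\psi_0$ satisfies $\psi(T)=\psi_1$.*

The space $D(H^s)$ contains all finite superpositions of eigenstates, and all of $C_c^\infty(\Omega)$. The potentials in the theorem are dense in $C_0^1$. The next result shows that "dense" cannot be improved to "generic".

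**Proposition 2.** *There is a residual subset of $C_0^1$, containing $C_c^\infty(\Omega;\mathbb R)$, such that for each $W$ in it some unit state of $\bigcap_nD(H^n)$ cannot be reached from the ground state in any finite time by any $L^1$ control.*

The potential $W^\sharp$ is specially constructed, the exponent $s$ is very large, and controls joining distant states may be large. The case of a prescribed smooth potential, such as $W=x_1$, remains open.

### Method

We do not linearize in $u$. The potential is a sum of rapidly oscillating packets $g_r(x)\cos(\xi_r\cdot x)$. A control oscillating near the frequency $|\xi_r|^2$, but not at it, produces at second order an effective potential $\pm g_r^2$. This is the AC Stark shift of atomic physics. One scalar control can therefore address many effective potentials independently. An arithmetic choice of frequencies excludes resonances to every fixed order. Successive generations of packets then remove successive errors, on time intervals with summable lengths. The next term of the effective operator is a kinetic energy, which we use to speed up time.

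The iteration is in the spirit of Nash's schemes and of Lebeau–Robbiano [16]. Specially designed quadratic terms were used for parabolic control in [17], and a time contraction by dilations in [10]. Lemma 10 adapts the Lyapunov method of [5]. Besides standard elliptic theory, we use one published result.

**Theorem A** (Mason–Sigalotti [9]). *For a residual set of real $V'\in L^\infty(\Omega)$, the gaps between consecutive Dirichlet eigenvalues of $-\Delta+V'$ are linearly independent over $\mathbb Q$.*

## 2. The potential

Adding a constant to $V$ only changes the phase of the target. So we assume that the eigenvalues of $H$ are $0=\lambda_0<\lambda_1\le\cdots$. Let $\phi_k$ be real orthonormal eigenfunctions, with $\phi=\phi_0>0$. Write $\|\cdot\|$ for the $L^2$ norm and $\|f\|_n=\|(1+H)^nf\|$. Inner products are linear in the second argument. Let $\Pi_\lambda$ be the spectral projector onto $[0,\lambda]$, and $\Pi_\lambda^\perp=1-\Pi_\lambda$.

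Put $\rho(x)=\operatorname{dist}(x,\partial\Omega)$. We use three standard facts:

* Hardy's inequality $\|f/\rho\|\le C\|\nabla f\|$ holds on $H_0^1$.
* Harnack chains give $\phi\ge C^{-1}\rho^C$. Harnack's inequality and interior estimates give $|\partial^\beta\phi|\le C_\beta\rho^{-|\beta|}\phi$.
* The rank of $\Pi_\lambda$ is at most $C\lambda^{d/2}$ for $\lambda\ge1$.

Fix smooth cutoffs $0\le\chi_\ell\le1$, equal to $0$ where $\rho\le\ell$ and to $1$ where $\rho\ge2\ell$, with $|\partial^\beta\chi_\ell|\le C_\beta\ell^{-|\beta|}$.

**Lemma 3.** *There are $c>0$ and an integer $q\ge1$ with the following property. For $\mu\ge2$ and $\lambda_k\le\mu^2$, there is a real smooth $\Gamma_k$, supported in $\{\rho\ge2c/\mu\}$, such that*
$$\langle\phi_l,\Gamma_k\phi\rangle=\mathbf 1_{k=l}\quad(\lambda_l\le\mu^2),\qquad |\partial^\beta\Gamma_k|\le C_\beta\mu^{q+|\beta|}.$$

*Proof.* For $f$ in the range of $\Pi_{\mu^2}$, Hardy's inequality gives $\int(1-\chi_\ell)|f|^2\le C\ell^2\mu^2\|f\|^2$. Take $\ell=2c/\mu$ with $c$ small. Then $\Pi_{\mu^2}\chi_\ell\Pi_{\mu^2}\ge\frac12$ on that range. So the range contains a real $F_k$ with $\Pi_{\mu^2}(\chi_\ell F_k)=\phi_k$ and $\|F_k\|\le2$.

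Set $\Gamma_k=\chi_\ell F_k/\phi$. Since $\|H^nF_k\|\le2\mu^{2n}$, interior estimates give $|\partial^\beta F_k|\le C_\beta\mu^{d/2+|\beta|}$ on $\{\rho\ge\ell\}$. The bounds on $\phi$ finish the proof. ∎

**Scales.** Let $p=6d+q+6$ and $\mu_1=2$, and define
$$h_j=\mu_j^p,\qquad K_j=h_j^{40},\qquad \mu_{j+1}=K_j^{16},\qquad\delta_j=K_j^{-4}.$$
Then $\delta_{j+1}=\mu_j^{-N}$, where $N=102400p^2$. Put $m=4N+4$.

When working at level $j$ we drop the index from $\mu,h,K$. Constants in $\lesssim$ are independent of $j$, and of the parameters $\nu,\varrho,\delta$ introduced below. They may depend on the number of derivatives taken. All assertions concern sufficiently large $j$.

**Channels.** Fix a family $\mathcal F=\{f_1,f_2,\dots\}\subset C_c^\infty(\Omega;[0,1])$ which is dense in $L^2(\Omega;[0,1])$ and contains every $\chi_{1/n}$. A *channel* is a pair $(g_r,e_r)$ consisting of a real function and a coordinate unit vector. At level $j$ the channels $r=1,\dots,R$ are:

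* the functions $\chi_{c/\mu}\pm\mu^{-q}\Gamma_k$ for $\lambda_k\le\mu^2$, each with an arbitrary direction;
* the functions $f_1,\dots,f_{n(j)}$, each with each of the $d$ directions.

We let $n(j)\to\infty$ so slowly that
$$R\lesssim\mu^d,\qquad\operatorname{supp}g_r\subset\Omega_\mu:=\{\rho\ge c/\mu\},\qquad|\partial^\beta g_r|\lesssim\mu^{|\beta|}.$$
For the last bound it suffices that $|\partial^\beta f_n|\le\mu$ whenever $n\le n(j)$ and $1\le|\beta|\le n(j)$. Note that $R^6\lesssim h$ and $R\mu^{q+6}\lesssim h$, and that
$$4\mu^{-q}\Gamma_k=(\chi_{c/\mu}+\mu^{-q}\Gamma_k)^2-(\chi_{c/\mu}-\mu^{-q}\Gamma_k)^2.\tag{2}$$

Define
$$\xi_r=(K+h^5r)e_r,\qquad W_j=2K^{-5/4}\sum_{r=1}^Rg_r\cos(\xi_r\cdot x),\qquad W^\sharp=\sum_{j\ge1}W_j .$$
We have $\|W_j\|_{C^n}\lesssim RK^{n-5/4}$, so $W^\sharp\in C_0^1$.

Fix $W=W_*+W^\sharp$ with $W_*\in C_c^\infty(\Omega;\mathbb R)$, and write $W_{\le j}=W_*+W_1+\dots+W_j$. Then $|\partial^\beta W_{\le j}|\lesssim K_j^{|\beta|}$.

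## 3. Regularity

Let $I=[0,\tau]$ with $\tau\le1$, and write $|v|_n=\sup_I\|\partial_t^nv\|$. The next lemma shows that regularity of a control in time gives regularity of the final state, even when the potential is rough.

**Lemma 4.** *Let $A(t)=H+B(t)$, with $B$ symmetric and constant near each end of $I$. Let $F\in C_c^\infty((0,\tau);L^2)$, and let $i\partial_tv=Av+F$.*

*(a) If $B$ is smooth with values in the bounded operators on $L^2$, then*
$$|v|_n\le\|A(0)^nv(0)\|+|F|_n+\sum_{k=1}^n\binom nk\sup_I\|B^{(k)}\|\,|v|_{n-k}.$$

*(b) If $B\in C_c^\infty((0,\tau);\mathcal L(H_0^1,H^{-1}))$ and $B\ge-C_0$, then*
$$\sup_I\|\partial_t^nv\|_{H^1}\le C\Big(\|v(0)\|_{n+1}+\sum_{k\le n+1}|F|_k\Big).$$
*Here $C$ depends on $B$ only through $C_0$ and a bound for its $C^{n+1}$ norm.*

*In both cases $\|A(\tau)^nv(\tau)\|\le|v|_n$.*

*Proof.* We prove the bounds for Galerkin approximations in the eigenbasis of $A(0)$ and pass to the limit. The function $v_n=\partial_t^nv$ satisfies
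$$i\partial_tv_n=Av_n+F_n,\qquad F_n=F^{(n)}+\sum_{k=1}^n\binom nkB^{(k)}v_{n-k},\qquad v_n(0)=(-iA(0))^nv(0).$$
Unitarity gives (a).

For (b), multiply $v$ and $F$ by $e^{-iCt}$, so that the form of $A$ becomes equivalent to the squared $H^1$ norm. We have
$$\frac d{dt}\big(\langle v_n,Av_n\rangle+2\operatorname{Re}\langle v_n,F_n\rangle\big)=\langle v_n,B'v_n\rangle+2\operatorname{Re}\langle v_n,F_n'\rangle .$$
The $H^{-1}$ norm of $F_n$ is controlled by the data and the $H^1$ norms of $v_0,\dots,v_{n-1}$. That of $F_n'$ also involves $v_n$. Gronwall's lemma and induction give (b).

Near $\tau$ we have $v(t)=e^{-i(t-\tau)A(\tau)}v(\tau)$, which gives the last claim. ∎

We will often use the following consequence of (a). If $u\in C_c^\infty(0,\tau)$ and $|u^{(k)}|\lesssim K^{2k+2}$ for all $k$, then solutions of (1) satisfy
$$|\psi|_n+\|\psi(\tau)\|_n\lesssim\sum_{l\le n}K^{4(n-l)}\|\psi(0)\|_l\lesssim K^{4n}\|\psi(0)\|_n .\tag{3}$$
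The same holds with $W_{\le j}$ in place of $W$.

**Sizes.** Fix a level and a number $\nu\in[1,\mu^{3/2}]$. The following bounds are required for all $k$ and $\beta$.

* A coefficient $a(t,x)$ has *size* $S$ if $|\partial_t^k\partial_x^\beta a|\lesssim S\nu^k\mu^{|\beta|}$.
* A function $v$ has *size* $S$ if $|v|_k\lesssim S\nu^k$ and $\sup_I\|\partial_t^k\partial_x^\beta v\|_{L^2(\Omega_\mu)}\lesssim S\nu^k\mu^{|\beta|}$.
* A differential operator $\sum a_{k\beta}\partial_t^k\partial_x^\beta$, of order bounded independently of $j$, has *size* $S$ if each $a_{k\beta}$ has size $S\nu^{-k}\mu^{-|\beta|}$.

Sizes are upper bounds. They multiply when operators are composed. They also multiply when an operator is applied to a function, provided one of the two is supported in $\Omega_\mu$. The operator $L=i\partial_t+\Delta-V$ has size $\mu^2$.

**Lemma 5.** *Let $A(t)$ be a uniformly elliptic second-order operator in $x$, of size $\mu^2$. Suppose $i\partial_tv=Av+F$, where $F$ has size $S$ and is supported in $\Omega_\mu$. If $|v|_k\lesssim S\nu^k$ for all $k$, then $v$ has size $S$.*

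*Proof.* Put $v_k=\nu^{-k}\partial_t^kv$. Then
$$\mu^{-2}Av_k=i\nu\mu^{-2}v_{k+1}-\mu^{-2}\nu^{-k}F^{(k)}-\sum_{l=1}^k\binom kl\mu^{-2}\nu^{-l}A^{(l)}v_{k-l}.$$
Cover $\Omega_\mu$, with bounded overlap, by balls of radius $c/(4\mu)$ centred in it, and dilate $x$ by $\mu$. All coefficients in the displayed equation are then bounded with all their derivatives. Suppose all $v_k$ are locally bounded in $H^n$. Interior regularity then bounds $v_0,v_1,\dots$ successively in $H^{n+2}$ on smaller balls. Induct on $n$ and sum over the balls. ∎

## 4. The effect of an oscillating control

Put $\theta=\sqrt2-1$, $\eta_1=-\theta$ and $\eta_2=1-\theta$. For $r\le R$ and $\sigma=1,2$, let $\alpha_{r\sigma}\in C_c^\infty(0,\tau)$ be real coefficients of size $\varrho\le h$. Define
$$\omega_{r\sigma}=K^2+2K(h^5r-h\eta_\sigma),\qquad a_{r\sigma}=K^{7/4}(h|\eta_\sigma|)^{1/2}\alpha_{r\sigma},$$
$$w=2\sum_{r,\sigma}\frac{a_{r\sigma}(t)}{\omega_{r\sigma}}\sin(\omega_{r\sigma}t),\qquad u=w'.\tag{4}$$
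Then
$$|u^{(k)}|\lesssim R\,h^{1/2}\varrho\,K^{2k+7/4}\lesssim K^{2k+2}.\tag{5}$$
With $D_r=-ie_r\cdot\nabla$, set
$$E_0=\sum_r\Big[(\alpha_{r1}^2-\alpha_{r2}^2)\,g_r^2+\frac1{h^2}\Big(\frac{\alpha_{r1}^2}{\theta^2}-\frac{\alpha_{r2}^2}{(1-\theta)^2}\Big)g_rD_r^2g_r\Big],\tag{6}$$
where $g_rD_r^2g_r$ is a composition of operators.

**Proposition 6.** *There is a differential operator $E$, with coefficients supported in a compact subset of $(0,\tau)\times\Omega_\mu$, such that:*

*(i) $E-E_0$ has size $\varrho^2h^{-3}$.*

*(ii) Let $v\in C(I;D(H))$ have size $1$, with $|(L-E)v|_0\lesssim\mu^{-N-3}$. Let $\psi$ solve (1) with potential $W_{\le j}$, control (4), and $\psi(0)=v(0)$. Then $\|\psi(\tau)-v(\tau)\|\lesssim\mu^{-N-3}$.*

*Proof.* **Step 1: a gauge transformation.** Write $Y=W_{\le j-1}$, a coefficient of size $1$ supported in $\Omega_\mu$. The substitution $\psi=e^{-iwY}\Psi$ turns the equation into $L\Psi=P\Psi$, where
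$$P=w'W_j+iw(2\nabla Y\cdot\nabla+\Delta Y)+w^2|\nabla Y|^2 .$$
Call a function $\gamma=\xi\cdot x-\omega t$ a *phase*. Expanding the sines and cosines writes $P$ as a sum of $O(R^2)$ terms, each of which is $e^{i\gamma}$ times a differential operator. There are two kinds.

* *Principal terms* come from $w'W_j$. Their phases are $\pm\xi_r\cdot x\pm\omega_{r'\sigma}t$. Their coefficients are $K^{-5/4}g_r(a_{r'\sigma}\pm ia_{r'\sigma}'/\omega_{r'\sigma})$, of size $(Kh)^{1/2}\varrho$.
* *Secondary terms* have $\xi=0$. Those linear in $w$ have size $K^{-1/4}h^{1/2}\varrho\mu^2\le\varrho h^{-9}$. Those quadratic in $w$ have size $\varrho^2h^{-18}\le\varrho h^{-9}$.

**Step 2: there are no resonances.** Fix an integer $M\ge4$. A sum of at most $M$ of these phases has
$$\xi=K\mathbf a+h^5\mathbf b,\qquad\omega=kK^2+2Kh(k\theta+l),$$
with $\mathbf a,\mathbf b\in\mathbb Z^d$ and $k,l\in\mathbb Z$. Here $|\mathbf a|+|k|\lesssim1$, $|\mathbf b|\lesssim R$ and $|l|\lesssim h^4R$. Its detuning is
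$$\kappa_\gamma:=|\xi|^2-\omega=(|\mathbf a|^2-k)K^2+2Kh(h^4\mathbf a\cdot\mathbf b-l-k\theta)+h^{10}|\mathbf b|^2 .$$
The middle term is $o(K^2)$ and the last is $o(K)$. There are four cases.

1. If $|\mathbf a|^2\ne k$, then $|\kappa_\gamma|\ge K^2/2$.
2. If $|\mathbf a|^2=k\ne0$, then $|\kappa_\gamma|\gtrsim Kh$, because $h$ is an integer, $\theta$ is irrational and $k$ is bounded.
3. If $\mathbf a=0$, $k=0$ and $l\ne0$, then $|\kappa_\gamma|\ge Kh$.
4. If $\mathbf a=0$ and $k=l=0$, then $\kappa_\gamma=|\xi|^2$. This is at least $h^{10}$ unless $\gamma=0$.

Put $\langle\gamma\rangle=|\kappa_\gamma|^{1/2}$ for $\gamma\ne0$, and $\langle0\rangle=1$. Then $h^5\lesssim\langle\gamma\rangle\lesssim K$ for $\gamma\neq0$.

A principal term changes $\mathbf a$ by a unit vector. So one of the two phases it connects falls under case 1 or 2. It follows that every term of $P$ taking a phase $\gamma$ to a phase $\gamma'$ has size
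$$\varrho\max(\langle\gamma\rangle,\langle\gamma'\rangle).\tag{7}$$

**Step 3: an approximate solution.** We work with formal finite sums $\sum e^{i\gamma}f_\gamma$, and write $Z$ for the projection onto the term $\gamma=0$. We have
$$L(e^{i\gamma}f)=e^{i\gamma}(-\kappa_\gamma+X_\gamma)f,\qquad X_\gamma=2i\xi\cdot\nabla+L.$$
For $\gamma\ne0$, Step 2 shows that $X_\gamma/\kappa_\gamma$ has size $\mu/h$. Define $G=Q=0$ on the zero phase, and otherwise
$$G(e^{i\gamma}f)=-\frac{e^{i\gamma}}{\kappa_\gamma}\sum_{n<M}\Big(\frac{X_\gamma}{\kappa_\gamma}\Big)^nf,\qquad Q(e^{i\gamma}f)=e^{i\gamma}\Big(\frac{X_\gamma}{\kappa_\gamma}\Big)^Mf.\tag{8}$$
Then $LG=1-Z-Q$, and $G$ has size $\langle\gamma\rangle^{-2}$ on the phase $\gamma$. Set
$$\Psi=\sum_{n=0}^{M-1}(GP)^nv,\qquad P_n=P(GP)^{n-1},\qquad E=\sum_{n=1}^{M-1}ZP_n,$$
where $v$ is assigned the zero phase. Telescoping gives
$$(L-P)\Psi=(L-E)v-\sum_{n=1}^{M-1}QP_nv-P_Mv.\tag{9}$$

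For $n\ge2$, the operator $P_n$ is a sum over $O(R^{2n})=O(h^{n/3})$ paths of phases $0=\gamma_0,\gamma_1,\dots,\gamma_n$, with $\gamma_1,\dots,\gamma_{n-1}\ne0$. By (7), one path has size
$$\prod_{l=1}^n\frac{\varrho\langle\gamma_{l-1}\rangle\langle\gamma_l\rangle}{\min(\langle\gamma_{l-1}\rangle,\langle\gamma_l\rangle)}\ \prod_{l=1}^{n-1}\langle\gamma_l\rangle^{-2}\lesssim\varrho^nh^{-5(n-2)}\langle\gamma_n\rangle\le\varrho^2h^{-4(n-2)}\langle\gamma_n\rangle .$$
Hence $ZP_n$ has size $\varrho^2h^{8-11n/3}$, which is at most $\varrho^2h^{-3}$ for $n\ge3$. Likewise, the last two terms of (9) have norm at most a constant times
$$Kh^3(\mu/h)^M+Kh^{10-11M/3}.$$
Choose $M$, depending only on $p$, so that this is $O(\mu^{-N-3})$.

The function $e^{-iwY}\Psi-v$ has compact support in $(0,\tau)\times\Omega$. So $e^{-iwY}\Psi$ takes values in $D(H)$ and agrees with $v$ at both ends of $I$. Duhamel's formula and unitarity give (ii).

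**Step 4: the terms $ZP_1$ and $ZP_2$.** Only $w^2|\nabla Y|^2$ contributes to $ZP_1$. This contribution, and those of pairs of secondary terms to $ZP_2$, have total size $R^4\varrho^2h^{-18}$. All other contributions to $ZP_2$ come from two principal terms with opposite phases $\gamma$ and $-\gamma$, the first acting first.

If $\gamma=\pm\xi_r\cdot x+\omega_{r'\sigma}t$, then $\kappa_\gamma\ge K^2$. If $\gamma=\pm\xi_r\cdot x-\omega_{r'\sigma}t$ with $r'\ne r$, then $|\kappa_\gamma|\ge Kh^5$. These paths have total size $R^2\varrho^2h^{-4}\lesssim\varrho^2h^{-3}$.

There remain the phases $\gamma=\pm\xi_r\cdot x-\omega_{r\sigma}t$. For these,
$$\kappa_\gamma=2Kh\eta_\sigma+h^{10}r^2=2Kh\eta_\sigma\,(1+O(h^{-30})),$$
and $X_\gamma/\kappa_\gamma=\mp D_r/(h\eta_\sigma)$ up to an operator of size $h^{-30}$. The terms $a'_{r\sigma}/\omega_{r\sigma}$ give a relative error $\nu/K^2$. Also $K^{-5/2}a_{r\sigma}^2=Kh|\eta_\sigma|\alpha_{r\sigma}^2$. When we add the two signs, the odd powers of $D_r$ cancel and we obtain
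$$-\operatorname{sgn}(\eta_\sigma)\,\alpha_{r\sigma}^2\;g_r\Big(1+\frac{D_r^2}{h^2\eta_\sigma^2}\Big)g_r ,$$
up to size $\varrho^2(\mu/h)^4$. Summing over $r$ and $\sigma$ gives $E_0$. Since $R\mu^4\lesssim h$, this proves (i). ∎

The later generations of packets are far from resonance with this control, and their effect is smaller than $\delta_{j+1}$.

**Lemma 7.** *Let $u\in C_c^\infty(0,\tau)$ satisfy $|u^{(k)}|\lesssim K_j^{2k+2}$ for all $k$, and let $\|\psi(0)\|_n\lesssim K_j^{4n}$ for all $n$. Then the final states of (1) for the potentials $W$ and $W_{\le j}$ differ in $L^2$ by $O(K_{j+1}^{-17/4})=o(\delta_{j+1})$.*

*Proof.* Work at level $j+1$, so that $\mu,K,R$ refer to that level, and take $\nu=\mu$. Let $\psi$ be the solution for $W_{\le j}$. The coefficient $u$ has size $\mu$, and $L'=L-uW_{\le j}$ has size $\mu^2$. By (3) and Lemma 5, $\psi$ has size $1$.

The phases $\pm\xi_r\cdot x$ of $W_{j+1}$ have detuning at least $K^2$. Define $G$ and $Q$ by (8), with $L'$ in place of $L$ and with $M=6$. On these phases $G$ has size $K^{-2}$ and $Q$ has size $(\mu/K)^6$.

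The function $z=G(uW_{j+1}\psi)$ has compact support in $(0,\tau)\times\Omega$, and $|z|_0\lesssim R\mu K^{-13/4}$. Moreover
$$(L'-uW_{j+1})(\psi+z)=-Q(uW_{j+1}\psi)-uW_{j+1}z .$$
The right side has norm $O(R^2\mu^2K^{-9/2})=O(K^{-17/4})$. Finally, $\|u(W-W_{\le j+1})\|_\infty\lesssim\mu/K_{j+2}\le K^{-5}$. Apply Duhamel's formula. ∎

## 5. Exact steering to the ground state

**Lemma 8** (one correction). *Let $\mu\le\nu\le\mu^{3/2}$ and $\mu^{-N-1}\le\delta\le2\delta_j$. Let $\psi=\Pi_\nu\psi$ be a unit vector with $\|\psi-\phi\|\le\delta$. There is a control of the form (4) on $[0,1/\nu]$, with $|u|\lesssim K^{-1/5}$, whose final state $\psi'$ for the potential $W_{\le j}$ satisfies*
$$\|\psi'-\phi\|\lesssim\delta\mu^{-2},\qquad\|\Pi_{\nu'}^\perp\psi'\|\lesssim\mu^{-N-3},\qquad\text{where }\nu'=\nu\mu^{1/(2N+2)}.$$

*Proof.* Put $\tau=1/\nu$, $z=\psi-\phi$ and $z_k=\langle\phi_k,z\rangle$. Write $\hat f(\lambda)=\int f(t)e^{i\lambda t}dt$.

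Fix $\zeta_0\in C_c^\infty(0,1)$, nonnegative and of integral one, and let $\zeta(t)=\nu\zeta_0(\nu t)$. Then $|\hat\zeta(\lambda)|\ge\cos1$ for $0\le\lambda\le\nu$, and $\widehat{\zeta'}=-i\lambda\hat\zeta$. So for $\lambda_k\le\nu$ there are real linear combinations $y_k$ of $\zeta$ and $\zeta'$, with coefficients $O(\delta)$, such that
$$i\hat y_k(\lambda_k)=z_k\quad(k\ge1),\qquad\hat y_0(0)=\operatorname{Im}z_0 .$$
By (2),
$$U:=\sum_{\lambda_k\le\nu}y_k(t)\Gamma_k=\sum_rb_r(t)g_r^2,$$
with real $b_r$ of size $\delta\nu^2\mu^q\le\delta\mu^{q+3}$.

Let $\zeta_1\in C_c^\infty(0,1)$ be real and equal to one on the support of $\zeta_0$. Choose
$$\varrho^2=\delta\mu^{q+4},\qquad\alpha_{r1}=\varrho\,\zeta_1(\nu t)\sqrt{1+b_r/\varrho^2},\qquad\alpha_{r2}=\varrho\,\zeta_1(\nu t).$$
These amplitudes have size $\varrho$, and $\alpha_{r1}^2-\alpha_{r2}^2=b_r$. Since $\varrho\lesssim K^{-2}h^{1/2}$, estimate (5) gives $|u|\lesssim K^{-1/4}h^2=K^{-1/5}$. By Proposition 6(i), $E-U$ has size $\varrho^2(R\mu^2h^{-2}+h^{-3})\lesssim\delta\mu^{-2}$, and $E$ has size $\delta h\lesssim K^{-3}$.

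Let $v_0=e^{-itH}\psi$, and solve $Lv_{n+1}=Ev_n$ with $v_{n+1}(0)=0$ and Dirichlet conditions. By Lemmas 4(a) and 5, $v_n$ has size $(\delta h)^n$, and $v_0-\phi$ has size $\delta$. Thus Proposition 6(ii) applies to $v=\sum_{n\le N+3}v_n$, and
$$\|\psi'-v(\tau)\|\lesssim\mu^{-N-3}\le\delta\mu^{-2}.$$
Since $\|H^nv(\tau)\|\lesssim\nu^n$, we have $\|\Pi_{\nu'}^\perp v(\tau)\|\lesssim(\nu/\nu')^n$ for every $n$. This gives the second estimate of the lemma.

For the first, note that $\delta^2h^2\lesssim\delta\mu^{-2}$. So $v=\phi+\tilde z$ up to size $\delta\mu^{-2}$, where
$$\tilde z(t)=e^{-itH}\Big(z-i\int_0^te^{it'H}U(t')\phi\,dt'\Big).$$
Lemma 3 and the choice of $y_k$ give $\Pi_{\mu^2}\tilde z(\tau)=(\operatorname{Re}z_0)\phi$. Since $\|\psi\|=1$, we have $\operatorname{Re}z_0=-\|z\|^2/2=O(\delta^2)$. Finally, $\tilde z$ has size $\delta h$, so
$$\|\Pi_{\mu^2}^\perp\tilde z(\tau)\|\lesssim\delta h(\nu/\mu^2)^n\le\delta h\mu^{-n/2}$$
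for every $n$. Take $n=2p+4$. ∎

**Proposition 9.** *There is $j_0$ with the following property. Let $J\ge j_0$, and let $\psi$ be a unit vector such that*
$$\|\psi-\phi\|\le\delta_J,\qquad\|\Pi^\perp_{\sqrt{\mu_j}}\psi\|\le\delta_{j+1}/5\quad\text{for all }j\ge J.\tag{10}$$
*Then a continuous control, vanishing at both ends, steers (1) from $\psi$ exactly to $\phi$ in time at most $(N+1)\sum_{j\ge J}\mu_j^{-1}$.*

*Proof.* Take $j_0$ so large that this time is at most $1$. We perform stages $j=J,J+1,\dots$, each consisting of $N+1$ controls from Lemma 8. Let $\psi^{(j)}$ be the true state before stage $j$. We prove by induction that $\|\psi^{(j)}-\phi\|\le\delta_j$.

The whole control used before stage $j$ is smooth and compactly supported, and satisfies $|u^{(k)}|\lesssim K_{j-1}^{2k+2}$. By (3), its propagator has norm $O(K_{j-1}^{4m})=O(\mu^{m/4})$ on $D(H^m)$. Also $\|\Pi_{\sqrt\mu}\psi\|_m\lesssim\mu^{m/2}$. Splitting $\psi$ at energy $\sqrt\mu$ and using (10), we get
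$$\|\Pi_\mu^\perp\psi^{(j)}\|\le\delta_{j+1}/5+C\mu^{-m/4}\le\delta_{j+1}/4,$$
because $\mu^{-m/4}=\delta_{j+1}/\mu$. Let $\tilde\psi_0$ be the normalization of $\Pi_\mu\psi^{(j)}$. Then $\|\tilde\psi_0-\psi^{(j)}\|\le\delta_{j+1}/2$ and $\|\tilde\psi_0-\phi\|\le2\delta_j$.

For $l=0,\dots,N$, apply Lemma 8 to $\tilde\psi_l$ with
$$\nu=\mu^{1+l/(2N+2)},\qquad\delta=\max(2\delta_j\mu^{-l},\mu^{-N-1}),$$
and let $\tilde\psi_{l+1}$ be the normalization of $\Pi_{\nu'}\psi'$. Its distance to $\phi$ is $O(\delta\mu^{-2})$, hence at most $\delta/\mu$, so the process continues. At the end, $\|\tilde\psi_{N+1}-\phi\|\le\mu^{-N-1}$.

By Lemmas 7 and 8, the true propagator of the $l$-th control sends $\tilde\psi_l$ to within $o(\delta_{j+1})$ of $\tilde\psi_{l+1}$. The propagators are unitary, so these errors add. Hence
$$\|\psi^{(j+1)}-\phi\|\le\delta_{j+1}/2+o(\delta_{j+1})\le\delta_{j+1}.$$
All constants are independent of $\psi$ and $J$.

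Stage $j$ lasts at most $(N+1)/\mu_j$, and its control is $O(K_j^{-1/5})$. So the concatenated control extends continuously by zero to the limiting time. The solution is continuous in $L^2$, and therefore equals $\phi$ at that time. ∎

## 6. Global steering in small time

We first approach $\phi$ in a long time, using arbitrary bounded potentials. We then compress that motion into a short time, and reproduce it with the scalar control.

**Lemma 10.** *Let $\psi_0\in D(H^{m+1})$ be a unit vector and let $\varepsilon>0$. There are $S>0$ and a finite sum $U=\sum_la_l(t)F_l(x)$, with real $a_l\in C_c^\infty(0,S)$ and real $F_l\in L^\infty$, such that the solution of $i\partial_t\psi=(H+U)\psi$ starting from $\psi_0$ satisfies $\|\psi(S)-\phi\|_m<\varepsilon$.*

*Proof.* By Theorem A there are arbitrarily small $U_0\in L^\infty$ such that the eigenvalues of $H'=H+U_0$ satisfy
$$\lambda_k'-\lambda_0'=\lambda_{k_1}'-\lambda_{k_2}',\quad k\ge1\quad\Longrightarrow\quad(k_1,k_2)=(k,0).\tag{11}$$
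Let $\phi_k'$ be its real eigenfunctions, with $\phi_0'>0$.

Switch $U_0$ on, and later off, in unit time with fixed smooth profiles. By Lemma 4(a), these operations are bounded between $D(H^n)$ and $D(H'^n)$. As $U_0\to0$, the image of $\phi_0'$ under switching off tends to $\phi$ in $L^2$ and stays bounded in $D(H^{m+1})$. It therefore tends to $\phi$ in $D(H^m)$. Fix $U_0$ with $\|U_0\|_\infty\le1$ for which this error is less than $\varepsilon/2$.

It remains to steer a unit vector $\psi\in\mathcal X=D(H'^{m+1})$ arbitrarily close to $\phi_0'$ in $D(H'^m)$. We use the drift $H'$ and successive pulses $y\,a(t)F(x)$, with $y\in\mathbb R$. Pulses with $F=1$ adjust the global phase.

In the interaction picture, a pulse has Dyson series $\sum_k(-iy)^kB_k$, with
$$B_1=\int a(t)e^{itH'}Fe^{-itH'}dt.$$
Conjugation by $e^{it'H'}$ translates $a$. Differentiating in $t'$ gives $\|\operatorname{ad}_{H'}^lB_k\|\le k^lC^k/k!$ for $l\le m+1$. So the series equals $1-iyB_1+O(y^2)$ as an operator on $\mathcal X$. Also, with $\Lambda=(2+H')^{m+1}$, the commutator $[\Lambda,B_1]$ is bounded from $D(H'^m)$ to $L^2$.

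Since $\phi_0'>0$, the number $\langle\phi_0',B_1\psi\rangle$ cannot vanish for all $a$ and $F$. After one pulse we may therefore assume $\langle\phi_0',\psi\rangle\ne0$. Choose $\varepsilon_1>0$ so small that
$$\mathcal V(f)=\varepsilon_1\|\Lambda f\|^2-|\langle\phi_0',f\rangle|^2=\sum_kw_k|\langle\phi_k',f\rangle|^2$$
is negative at $\psi$. This function is invariant under $e^{-itH'}$, and $w_k>w_0$ for $k\ge1$.

Take a sequence $\psi_n$ minimizing $\mathcal V$ among the states reachable from $\psi$. It is bounded in $\mathcal X$. A subsequence converges weakly in $\mathcal X$, and strongly in $D(H'^m)$, to a unit vector $\psi_*=\sum c_k\phi_k'$. We have $\mathcal V(\psi_*)<0$, so $c_0\ne0$.

A further pulse changes $\mathcal V(\psi_n)$ by $y\mathcal D(\psi_n)+O(y^2)$, uniformly in $n$, where
$$\mathcal D(f)=2\operatorname{Im}\big(\varepsilon_1\langle\Lambda f,[\Lambda,B_1]f\rangle-\langle f,\phi_0'\rangle\langle\phi_0',B_1f\rangle\big).$$
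The two convergences give $\mathcal D(\psi_n)\to\mathcal D(\psi_*)$. Minimality forces $\mathcal D(\psi_*)=0$.

Delaying the pulse shows that $\mathcal D(e^{-itH'}\psi_*)=0$ for all $t\ge0$. This function of $t$ is the uniform limit of
$$-i\sum_{k,l\le n}(w_k-w_l)\bar c_kc_l\langle\phi_k',B_1\phi_l'\rangle e^{i(\lambda_k'-\lambda_l')t}.$$
Take its mean against $e^{-i(\lambda_k'-\lambda_0')t}$. By (11), $\bar c_kc_0\langle\phi_k',B_1\phi_0'\rangle=0$ for $k\ge1$. The matrix element is nonzero if $F=\operatorname{sgn}\phi_k'$ and $\hat a(\lambda_k'-\lambda_0')\ne0$. Hence $\psi_*=c_0\phi_0'$, as required. ∎

**Lemma 11.** *Let $\psi_0\in D(H^{m+2})$ be a unit vector, let $0<\tau\le1$ and let $\varepsilon>0$. There is an operator*
$$B(t)=b(t)^2\Big(-\chi\Delta\chi+\sum_fc_f(t)f^2\Big)\tag{12}$$
*such that the solution of $i\partial_tv=(H+B)v$ starting from $\psi_0$ satisfies $\|v(\tau)-\phi\|_m<\varepsilon$. Here $b\in C_c^\infty(0,\tau)$ and $c_f\in C^\infty(I)$ are real, $\chi\in\mathcal F$, the sum is over finitely many $f\in\mathcal F$, and $\chi\Delta\chi$ is a composition of operators.*

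*Proof.* Take $U$, $S$ and $\psi$ from Lemma 10. Free evolution preserves $\|\psi-\phi\|_m$, so we may assume $S>\tau$. Choose $0<t_0<\tau/2$ such that $U$ is supported in $(t_0,S-t_0)$. Choose a smooth $b$, positive on $(t_0,\tau-t_0)$ and zero elsewhere, with $\int b^2=S-\tau$.

Put $\vartheta(t)=t+\int_0^tb^2$. Then $v_\infty=\psi\circ\vartheta$ ends at $\psi(S)$ and solves the equation with
$$B_\infty=b^2\big(-\Delta+V+(1+b^{-2})\,U\circ\vartheta\big).$$
Since $U\circ\vartheta$ is compactly supported in $\{b>0\}$, the potential in parentheses is smooth in time. Splitting its spatial factors into positive and negative parts, we write it as a finite sum $\sum c_l(t)F_l^2$ with $0\le F_l\le1$.

Define $B_n$ by replacing $-\Delta$ with $-\chi_{1/n}\Delta\chi_{1/n}$, and each $F_l$ with elements of $\mathcal F$ converging to it in $L^2$. By Hardy's inequality, multiplication by $\chi_{1/n}$ is uniformly bounded on $H_0^1$. It therefore tends strongly to the identity there. So the $B_n$ satisfy the hypotheses of Lemma 4(b) uniformly, and $B_n(t)\to B_\infty(t)$ strongly as operators from $H_0^1$ to $H^{-1}$.

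The corresponding solutions $v_n$ are bounded in $C^1(I;H_0^1)$, and $v_n(\tau)$ is bounded in $D(H^{m+1})$. Moreover
$$\frac d{dt}\|v_n-v_\infty\|^2=2\operatorname{Im}\langle v_n-v_\infty,(B_n-B_\infty)v_\infty\rangle$$
tends to zero pointwise and boundedly. Hence $v_n(\tau)\to\psi(S)$ in $L^2$, and in $D(H^m)$ by interpolation. Take $B=B_n$ with $n$ large. ∎

### Proof of Theorem 1

It suffices to steer every unit $\psi_0\in D(H^s)$ to $\phi$ in time at most $T/2$, by a continuous control vanishing at both ends. Indeed, $\phi$ is real and stationary. If a control steers $\overline{\psi_1}$ to $\phi$, its time reversal steers $\phi$ to $\psi_1$. We may also assume $T\le1$.

Choose $J\ge j_0$ so large that the time in Proposition 9 is at most $T/4$, and so that $2\mu_j^{-m/2}\le\delta_{j+1}/10$ for all $j\ge J$. Apply Lemma 11 with $\tau=T/4$ and $\varepsilon=\delta_J/4$. Call the resulting operator $B$ and the resulting solution $v_0$. These are now fixed, and constants below may depend on them.

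We reproduce $B$ at a much higher level $J'$, with $\nu=1$. For large $J'$, all the profiles in (12) occur among the channels, in every direction. So
$$B=b^2\sum_r\big(\epsilon_r\,g_rD_r^2g_r+c_r(t)g_r^2\big),\qquad\epsilon_r\in\{0,1\},$$
where the number of terms is independent of $J'$. Put $c_\theta=\theta^{-2}-(1-\theta)^{-2}>0$, and fix $C_1>\max_r\sup|c_r|$. On these channels take
$$\alpha_{r1}=b\sqrt{\epsilon_rh^2/c_\theta+C_1+c_r},\qquad\alpha_{r2}=b\sqrt{\epsilon_rh^2/c_\theta+C_1},$$
and set the other amplitudes to zero. The amplitudes have size $\varrho=h$. By (6), $E_0-B$ has size $\mu^2h^{-2}$. By Proposition 6(i), $E-B$ therefore has size $1/h$.

Solve
$$(L-B)v_{n+1}=(E-B)v_n,\qquad v_{n+1}(0)=0,$$
with Dirichlet conditions. For initial data in $\bigcap_nD(H^n)$, Lemmas 4(b) and 5 show that $v_n$ has size $h^{-n}$. Proposition 6(ii) then applies to $v=\sum_{n\le N+3}v_n$. Let $\psi$ be the state reached at time $\tau$ by the true equation (1) with control (4). Using also Lemma 7, we obtain
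$$\|v(\tau)-v_0(\tau)\|_m\lesssim h_{J'}^{-1},\qquad\|\psi-v(\tau)\|=o(\delta_{J'+1})\qquad(J'\to\infty).\tag{13}$$

For fixed $B$, this construction is linear in the initial state. It uses finitely many derivatives, and their number depends only on $m$, $N$ and the truncation order $M$. So the bounds (13) hold with constants proportional to $\|\psi_0\|_s$, for some integer $s\ge m+2$ depending only on $\Omega$ and $V$. By density they hold for $\psi_0\in D(H^s)$. This defines $s$.

We check (10) for large $J'$. By (13), $\|\psi-\phi\|\le\delta_J$ and $\|v(\tau)\|_m\le2$. For $J\le j\le J'$,
$$\|\Pi^\perp_{\sqrt{\mu_j}}\psi\|\le2\mu_j^{-m/2}+\|\psi-v(\tau)\|\le\delta_{j+1}/5 .$$
For $j>J'$, estimates (3) and (5) give $\|\psi\|_m\lesssim K_{J'}^{4m}\le\mu_j^{m/4}$. Therefore
$$\|\Pi^\perp_{\sqrt{\mu_j}}\psi\|\le C\mu_j^{-m/4}=C\delta_{j+1}/\mu_j\le\delta_{j+1}/5 .$$
Proposition 9 now steers $\psi$ exactly to $\phi$ in a further time at most $T/4$. ∎

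## 7. Proof of Proposition 2

Let $\mathcal R_n(W)$ be the set of states reached from $\phi$ with $T+\|u\|_{L^1}\le n$. Let $\mathcal O_n$ be the set of $W\in C_0^1$ such that, for some $k\ge n$,
$$\sup_{\psi\in\mathcal R_n(W)}|\langle\phi_k,\psi\rangle|<\lambda_k^{-n}.$$
By Duhamel's formula the left side is Lipschitz in $W$ for the supremum norm, so $\mathcal O_n$ is open.

If $W\in C_c^\infty$, multiplication by $W$ is bounded on $D(H^{n+1})$. By Gronwall's lemma $\mathcal R_n(W)$ is bounded in that space, so $W\in\mathcal O_n$. Thus $\bigcap_n\mathcal O_n$ is residual and contains $C_c^\infty(\Omega;\mathbb R)$.

Let $W$ belong to this intersection. Choose an increasing sequence $n_l$, with corresponding indices $k_l$ strictly increasing, such that $\sum_l\lambda_{k_l}^{-2n_l}<1$. For a suitable $c_0$, the vector
$$\psi_1=c_0\phi+\sum_l\lambda_{k_l}^{-n_l}\phi_{k_l}$$
has norm one and lies in every $D(H^n)$. It belongs to no $\mathcal R_{n_l}(W)$, so it is not reachable. ∎
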